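\documentclass[a4paper]{amsart}

\usepackage{geometry}
\usepackage{enumitem}
\usepackage{amssymb}
\usepackage[mathscr]{euscript}
\usepackage{hyperref}

\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\TR}{TR}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUP}{\mathrm{MUP}}
\newcommand{\BP}{\mathrm{BP}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cat}[1]{\mathscr{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
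\newtheorem{corollary}[theorem]{Corollary}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{A Lichtenbaum--Quillen theorem for complex cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the algebraic K-theory of $\MU$ agrees in nonnegative degrees with the limit of its telescopic localizations. This answers a question of Blumberg--Mandell--Yuan. On the way we prove that the K-theory of every $\MU$-algebra satisfies the telescope conjecture at all heights and primes. The proofs go through TR. They use the action of curves on K-theory, together with estimates that are uniform enough to survive infinite products.
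\end{abstract}

\maketitle

\section{Introduction}

This note is about the Lichtenbaum--Quillen property at infinite chromatic height. Fix a prime $p$. In Waldhausen's formulation~\cite{Wal84}, the classical property says that the map $\K(\Z)_{(p)} \to L_1\K(\Z)$ is an isomorphism on homotopy groups in large degrees. Following the calculations of Ausoni--Rognes~\cite{AR02} at height one, Hahn--Wilson~\cite{HW22} proved the same for
\[
	\K(\BP\langle n \rangle)_{(p)} \to L_{n+1}^f \K(\BP\langle n \rangle).
\]
For a ring of infinite height one has to use all the localizations at once. Blumberg--Mandell--Yuan~\cite{BMY2} call a spectrum $Y$ \emph{telescopically semiconvergent} if
\[
	Y_{(p)} \to \varprojlim_n L_n^f Y
\]
is an isomorphism on homotopy groups in large degrees, and \emph{chromatically semiconvergent} if this holds with $L_n$ in place of $L_n^f$. The two notions have to be distinguished, since the telescope conjecture is false~\cite{BHLS23}. They prove that $\K(\S)$ is chromatically semiconvergent. They then ask for which rings $R$ the spectrum $\K(R)$ is telescopically semiconvergent, and they single out the cases $R = \S$ and $R = \MU$~\cite[\S1]{BMY2}.

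\subsection{Results}
We answer the question for $\MU$. Write $I_{\Z/p^\infty}$ for the $p$-local Brown--Comenetz dual.

\begin{introtheorem} \label{theorem:A}
At every prime $p$, there is a fiber sequence
\[
	\Sigma^{-3} I_{\Z/p^\infty}\K(\Z) \to \K(\MU)_{(p)} \to \varprojlim_n L_n^f \K(\MU).
\]
In particular, the second map is an isomorphism on $\pi_i$ for every $i \geq 0$. This last assertion also holds for $\BP$.
\end{introtheorem}

As far as we know, these are the first rings of infinite height for which the question has been decided. Theorem~\ref{theorem:A} combines two independent results. The first one says that K-theory produces no counterexample to the telescope conjecture out of an $\MU$-algebra.

\begin{introtheorem} \label{theorem:B}
Let $A$ be an $\E_1$-algebra over $\MU$, not necessarily connective. For every $n \geq 0$, the map
\[
	L_n^f \K(A) \to L_n \K(A)
\]
is an equivalence. Hence $L_{T(n)}\K(A) \simeq L_{K(n)}\K(A)$ for every $n \geq 1$.
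\end{introtheorem}

The telescope conjecture holds for all $\MU$-modules, but this does not imply Theorem~\ref{theorem:B}. Indeed, $\K(\MU)$ is not complex orientable, since it maps to $\K(\Z)$, which detects $\alpha_1$. Some hypothesis on $A$ is needed, because the counterexamples of~\cite{BHLS23} are K-theory spectra. The second result extends the chromatic semiconvergence theorem of~\cite{BMY2} from the sphere to a large class of rings.

\begin{introtheorem} \label{theorem:C}
Let $R$ be a connective $\E_2$-ring such that $H_*(R; \Z_{(p)})$ is a polynomial algebra on generators of positive even degree, with finitely many in each degree. Then $\TR(R)$ and $\TC(R)$ are chromatically complete. If $\pi_0 R$ is $\Z$ or $\Z_{(p)}$, then
\[
	\K(R)_{(p)} \to \varprojlim_n L_n \K(R)
\]
is an isomorphism on $\pi_i$ for every $i \geq 0$.
\end{introtheorem}

Theorem~\ref{theorem:C} applies to $\MU$, $\BP$, $\mathrm{MSU}$, $\mathrm{MSp}$ and Ravenel's spectra $X(m)$, and to $\mathrm{MSO}$ at odd primes. Theorem~\ref{theorem:B} also has a consequence for descent. Ben-Moshe--Carmeli--Schlank--Yanovski~\cite{BMCSY} proved that $K(n+1)$-local K-theory satisfies hyperdescent along cyclotomic towers, while~\cite{BHLS23} shows that the telescopic version fails in general.

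\begin{introcorollary} \label{corollary:D}
Let $R$ be a $T(n)$-local $\E_\infty$-algebra over $\MU$. Then $L_{T(n+1)}\K$ satisfies hyperdescent along the cyclotomic tower of $R$.
\end{introcorollary}

\subsection{Methods}
Our strategy comes from the work of Keenan--McCandless~\cite{KM23} on the $T(k)$-localization of $\TR$. The difficulty there is that $\TR$ is an infinite limit, with which localization does not commute. They identify $\TR$ with the spectrum of curves on K-theory~\cite{McC21}, and so with the fiber of a map between two infinite products. They then control each product as a whole, using a single ring over which all the relevant endomorphism rings are modules. We apply this strategy to two properties other than acyclicity, namely the telescope conjecture and chromatic completeness. Our products are products of fixed point spectra, so we do not need the theorem on K-theory of products of additive $\infty$-categories that is used in~\cite{KM23}.

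For Theorem~\ref{theorem:B}, the purity theorem of Land--Mathew--Meier--Tamme~\cite{LMMT24} reduces us to connective covers of $K(j)$-local $\MU$-algebras. Such a ring becomes an algebra over $\BP\langle j \rangle$ at the top of an infinite tower of finite \'etale covers. The main observation is that this passage is split injective on $\TR$. The splitting is built from the curves $1 - \theta t$, where $\theta$ is an element of trace one. At the top of the tower, both products that compute $\TR$ are modules over the single ring $\TC^-(\BP\langle j \rangle)$. We show that this ring satisfies the telescope conjecture, by descent along polynomial rings in the style of~\cite{HW22,LW22}.

For Theorem~\ref{theorem:C}, we bound the flat dimension over $\MU_*$ of the terms in the products that compute $\MU \otimes \TR(R)$. The bound passes to the products because $\MU_*$ is coherent. We conclude by the argument of Hopkins--Ravenel~\cite[\S8.6]{Rav92}, in a form close to Barthel's criterion~\cite{Bar16}, which was applied to $\TC(\S)$ in~\cite{BMY1}.

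\section{Preliminaries on chromatic towers and TR}

From now on spectra are tacitly $p$-localized, except for rings to which we apply K-theory. We write $\K$ for nonconnective K-theory, $\TR$ and $\TC$ for the $p$-typical theories, and $\T$ for the circle group. A spectrum is \emph{even} if its odd homotopy groups vanish. We use that $L_n^f$ and $L_n$ are smashing, and we put $C_nY = \fib(Y \to L_nY)$.

\begin{definition}
Let $\cat{T}$ be the class of spectra $Y$ such that $L_n^fY \to L_nY$ is an equivalence for all $n$. A spectrum $Y$ is \emph{chromatically complete} if $\varprojlim_n C_nY \simeq 0$. It is \emph{$d$-convergent} if $C_{n+d}Y \to C_nY$ is zero on homotopy groups for all $n \geq 0$.
\end{definition}

Membership in $\cat{T}$ and chromatic completeness only depend on the $p$-completion of $Y$. Indeed, the fiber of $Y \to Y_p^\wedge$ is rational.

\begin{lemma} \label{lemma:telescope}
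The class $\cat{T}$ is a thick tensor ideal. It contains every $\MU$-module, and every module over a ring that lies in $\cat{T}$. A spectrum $Y$ lies in $\cat{T}$ if and only if $T(h) \otimes Y$ is $L_h$-local for every $h \geq 2$.
\end{lemma}

\begin{proof}
Put $D_n = \fib(L_n^f\S \to L_n\S)$. Then $Y \in \cat{T}$ if and only if $D_n \otimes Y \simeq 0$ for all $n$. This gives the closure properties, and $\MU \in \cat{T}$ by~\cite{Rav93}. The spectrum $D_n \otimes Y$ is $L_n^f$-local and rationally trivial. It therefore vanishes if and only if $D_n \otimes T(h) \otimes Y \simeq 0$ for $1 \leq h \leq n$, that is, if and only if each of these $T(h) \otimes Y$ is $L_n$-local. For $h = 1$ this is automatic, by the telescope conjecture at height one.
\end{proof}

\begin{lemma} \label{lemma:convergent}
\leavevmode
\begin{enumerate}[leftmargin=2em, topsep=5pt, itemsep=5pt]
	\item The $d$-convergent spectra are closed under shifts and direct sums. An extension of a $d$-convergent spectrum by a $d'$-convergent spectrum is $(d+d')$-convergent.
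	\item Let $\{M_i\}$ be any family of $\MU$-modules such that each $\pi_*M_i$ has flat dimension at most $1$ over $\MU_*$. Then $\prod_i M_i$ is $2$-convergent.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the long exact sequence of homotopy groups. For (2), recall that $\pi_*C_n\MU = \Sigma^{-n-1}\MU_*/(p^\infty, \dots, v_n^\infty)$. So $\MU$ is $1$-convergent for reasons of parity. If $M$ is an $\MU$-module with $\pi_*M$ flat, then $\pi_*C_nM = \pi_*C_n\MU \otimes_{\MU_*} \pi_*M$, so $M$ is also $1$-convergent. Choose free modules $P_i \to M_i$ which surject on homotopy groups. Their fibers $P_i'$ have flat homotopy groups. The graded ring $\MU_*$ is coherent, so products of flat modules are flat. Hence $\prod_i P_i$ and $\prod_i P_i'$ are $1$-convergent, and (1) applies.
\end{proof}

The next result is proved exactly as the chromatic convergence theorem of Hopkins--Ravenel.

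\begin{proposition} \label{proposition:HR}
Let $Y$ be bounded below. If $\MU \otimes Y$ is $d$-convergent for some $d$, then $Y$ is chromatically complete.
\end{proposition}

\begin{proof}
We show that each tower $\{\pi_iC_nY\}_n$ is pro-zero. Let $J = \fib(\S \to \MU)$, which is $1$-connective. The spectrum $\MU \otimes J^{\otimes s} \otimes Y$ is a sum of shifts of $\MU \otimes Y$, so it is $d$-convergent. The image of $\pi_i(J^{\otimes s} \otimes C_{n+d}Y)$ in $\pi_i(J^{\otimes s} \otimes C_nY)$ therefore lifts to $\pi_i(J^{\otimes (s+1)} \otimes C_nY)$. By induction, the map $\pi_iC_{n+sd}Y \to \pi_iC_nY$ takes values in the image of
\begin{equation} \label{equation:filtration}
	\pi_i(J^{\otimes s} \otimes C_nY) \to \pi_i C_nY.
\end{equation}
Fix $i$ and $n$. For large $s$ we have $\pi_i(J^{\otimes s} \otimes Y) = 0$, so the source of~\eqref{equation:filtration} is a quotient of $\pi_{i+1}(J^{\otimes s} \otimes L_nY)$. By~\cite[Ch.~8]{Rav92}, the spectrum $L_n\S$ lies in the thick tensor ideal generated by $\MU$. Hence $J^{\otimes s} \otimes L_n\S \to L_n\S$ is null for large $s$, and then~\eqref{equation:filtration} is zero.
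\end{proof}

We use the following description of $\TR$ (cf.~\cite{KMN23}). Let $\cat{P}$ be the $\infty$-category of sequences $X = (X_r)_{r \geq 0}$, where $X_r$ is a spectrum with $C_{p^r}$-action, equipped with $C_{p^r}$-equivariant maps $\varphi \colon X_r \to X_{r+1}^{tC_p}$. It is stable and symmetric monoidal. Tensor products and colimits are formed termwise, and equivalences are detected termwise. The spectrum of maps from the unit to $X$ is
\begin{equation} \label{equation:TR}
	\TR(X) = \fib\Big( \mathrm{can} - \varphi \colon \prod_{r \geq 0} X_r^{hC_{p^r}} \to \prod_{r \geq 0} \big(X_{r+1}^{tC_p}\big)^{hC_{p^r}} \Big).
\end{equation}
A cyclotomic spectrum determines a constant sequence in $\cat{P}$, and this construction preserves tensor products and colimits. If $X$ is a bounded below cyclotomic spectrum, then the following facts hold by~\cite[\S II.4]{NS18}.
\begin{itemize}[leftmargin=2em, topsep=5pt, itemsep=5pt]
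	\item The spectrum~\eqref{equation:TR} is the classical $\TR$, and $(X^{tC_p})^{hC_{p^r}} \simeq X^{tC_{p^{r+1}}}$.
	\item It is the limit of a tower $\{\TR^r(X)\}$ whose layers are the spectra $X_{hC_{p^r}}$.
	\item After $p$-completion, $\TC(X)$ is the fiber of $F - 1 \colon \TR(X) \to \TR(X)$.
\end{itemize}

\begin{example} \label{example:curves}
Let $R$ be a connective $\E_\infty$-ring. An element $w \in \pi_0\TR(R)$ acts on every $\THH(R)$-module in $\cat{P}$. On the $r$th term it acts by its ghost component $w_r \in \pi_0\THH(R) = \pi_0R$. By~\cite{McC21}, $\TR(R)$ is the $p$-typical part of the spectrum of curves $\varprojlim_i \Omega\tilde{\K}(R[t]/t^i)$. For $\theta \in \pi_0R$, the curve $1 - \theta t$ gives the Teichm\"uller class $[\theta] \in \pi_0\TR(R)$, whose ghost components are $[\theta]_r = \theta^{p^r}$.
\end{example}

\section{Telescopic comparison results}

This section contains the proof of Theorem~\ref{theorem:B}, which we restate as follows.

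\begin{theorem} \label{theorem:telescope}
If $A$ is an $\E_1$-algebra over $\MU$, then $\K(A) \in \cat{T}$.
\end{theorem}

We need to compare $\TR$ at the two ends of an infinite tower of covers. Since $\TR$ does not preserve filtered colimits, we construct the splitting in $\cat{P}$, before forming the products in~\eqref{equation:TR}.

\begin{proposition} \label{proposition:splitting}
Let $R_0 \to R_1 \to \cdots$ be faithfully flat finite \'etale maps of connective $\E_\infty$-rings, with $p$ in the Jacobson radical of $\pi_0R_0$. Let $A$ be a connective $\E_1$-algebra over $R_0$, and put $A_k = A \otimes_{R_0} R_k$ and $A_\infty = \colim_k A_k$. Then $\TR(A)$ is a retract of $\TR(A_\infty)$.
\end{proposition}

\begin{proof}
Write $X^k \in \cat{P}$ for the object determined by $\THH(A_k)$. We first show that $X^k \to X^{k+1}$ has a retraction. Since $R_{k+1}$ is a finitely generated projective $R_k$-module, restriction of scalars preserves perfect modules. It induces transfer maps
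\[
	\tr \colon X^{k+1} \to X^k \qquad \text{and} \qquad \tr \colon \TR(R_{k+1}) \to \TR(R_k).
\]
On $\pi_0\THH$, the transfer from $R_{k+1}$ to $R_k$ is the trace $\Tr \colon \pi_0R_{k+1} \to \pi_0R_k$. The trace of a faithfully flat finite \'etale algebra is surjective, so we may choose $\theta$ with $\Tr(\theta) = 1$. The two ways around the square
\[
	\begin{array}{ccc}
	\Perf(A_k) \otimes \Perf(R_{k+1}) & \longrightarrow & \Perf(A_{k+1}) \\
	\downarrow & & \downarrow \\
	\Perf(A_k) \otimes \Perf(R_k) & \longrightarrow & \Perf(A_k)
	\end{array}
\]
both send $(M, N)$ to $M \otimes_{R_k} N$. It follows that the composite
\[
	X^k \to X^{k+1} \xrightarrow{[\theta]} X^{k+1} \xrightarrow{\tr} X^k
\]
is multiplication by $\tr[\theta] \in \pi_0\TR(R_k)$. By Example~\ref{example:curves}, the $r$th ghost component of this class is
\[
	\Tr(\theta^{p^r}) \equiv \Tr(\theta)^{p^r} = 1 \pmod p.
\]
This is a unit, because $p$ lies in the Jacobson radical of the finite $\pi_0R_0$-algebra $\pi_0R_k$. So the composite is an equivalence, and there is a retraction $\rho_k \colon X^{k+1} \to X^k$.

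The maps $\rho_0 \circ \dots \circ \rho_{k-1} \colon X^k \to X^0$ are compatible up to homotopy. They therefore extend to a retraction $\colim_k X^k \to X^0$ in $\cat{P}$. This colimit is the object determined by $\THH(A_\infty)$, and we apply~\eqref{equation:TR}.
\end{proof}

Let $\BP\langle j \rangle$ denote an $\E_3$-$\MU$-algebra form of the truncated Brown--Peterson spectrum, which exists by~\cite[Theorem A]{HW22}. At the top of the tower we will apply the following result.

\begin{proposition} \label{proposition:BPn}
Let $j \geq 1$. Then $\TC^-(\BP\langle j \rangle) \in \cat{T}$. Consequently, $\TR(A) \in \cat{T}$ for every connective $\E_1$-algebra $A$ over $\BP\langle j \rangle$.
\end{proposition}

\begin{remark}
The class $\cat{T}$ is not closed under infinite products. The sphere is the limit of its Adams--Novikov tower, all of whose stages lie in $\cat{T}$, but $\S \notin \cat{T}$ by~\cite{BHLS23}. So to treat $\TR(A)$ it is not enough to consider the factors in~\eqref{equation:TR} one at a time. As in~\cite{KM23}, we need one ring that acts on all of them.
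\end{remark}

\begin{lemma} \label{lemma:even}
Let $M$ be a spectrum with $\T$-action whose underlying spectrum is even and admits an $\MU$-module structure. Then $M^{h\T} \in \cat{T}$.
\end{lemma}

\begin{proof}
Give $\MU$ and $\overline{\MU} = \cofib(\S \to \MU)$ the trivial action, and put $M_s = \overline{\MU}^{\otimes s} \otimes M$. Suppose that the underlying spectrum of $M_s$ is an even $\MU$-module. Then $\MU \otimes M_s$ is even, and $M_s \to \MU \otimes M_s$ is split injective on underlying spectra. So the underlying spectrum of $M_{s+1}$ is again an even $\MU$-module. By induction every $M_s$ is even, and hence so is every $M_s^{h\T}$.

Put $Y_s = \Sigma^{-s}M_s^{h\T}$. There are cofiber sequences
\[
	Y_{s+1} \to Y_s \to \Sigma^{-s}(\MU \otimes M_s)^{h\T}.
\]
The third term is an $\MU$-module, so $\cofib(Y_s \to Y_0) \in \cat{T}$ for all $s$. The first map is zero on homotopy groups for reasons of parity. Let $T(h)$ be the telescope of a finite complex $V$ with $c$ cells. By induction on the cells, $Y_{s+c} \to Y_s$ is zero on $\pi_*(V \otimes -)$, and hence on $\pi_*(T(h) \otimes -)$. Thus $\varprojlim_s T(h) \otimes Y_s \simeq 0$, and
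\[
	T(h) \otimes M^{h\T} \simeq \varprojlim_s \big( T(h) \otimes \cofib(Y_s \to Y_0) \big).
\]
The right-hand side is a limit of $L_h$-local spectra. We conclude by Lemma~\ref{lemma:telescope}.
\end{proof}

We recall two facts about the free $\E_1$-ring $\S[x]$ on a class of even degree $|x| \geq 0$, which we grade by giving $x$ weight one. First, $\S[x]$ refines to a graded framed $\E_2$-ring~\cite{DHLSW}. For $|x| = 0$ this is the usual $\E_\infty$-structure on the monoid ring. As a result, $\S[x]$ is a graded $\T$-equivariant $\THH(\S[x])$-module, and there is an equivariant module map $\THH(\S[x]) \to \S[x]$ which retracts the inclusion of $\S[x]$. Second, this $\E_2$-ring is built from $\E_2$-cells of even dimension. So any class of degree $|x|$ in an even $\E_2$-ring is the image of $x$ under some $\E_2$-map~\cite{ABM22,HW22}.

\begin{proof}[Proof of Proposition~\ref{proposition:BPn}]
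Write $B = \BP\langle j \rangle$ and $v_0 = p$. For $0 \leq i \leq j$, choose an $\E_2$-map $\S[x_i] \to B$ which sends $x_i$ to $v_i$. Since $B$ is an $\E_3$-ring, these multiply to an $\E_2$-map
\[
	P = \S[x_0] \otimes \dots \otimes \S[x_j] \to B.
\]
For each $i$ there is a cofiber sequence of graded $\T$-equivariant $\THH(\S[x_i])$-modules
\[
	\THH(\S[x_i]) \to N_i^0 \to N_i^1, \qquad N_i^0 = \S[x_i].
\]
We tensor these sequences together. It follows that $\THH(B)$ lies in the thick subcategory of spectra with $\T$-action generated by
\[
	M_\epsilon = \THH(B) \otimes_{\THH(P)} \big( N_0^{\epsilon_0} \otimes \dots \otimes N_j^{\epsilon_j} \big), \qquad \epsilon \in \{0, 1\}^{j+1}.
\]
The underlying spectrum of $M_\epsilon$ is a $B$-module, and hence an $\MU$-module. By Lemma~\ref{lemma:even}, the first assertion will follow if the $p$-completion of $M_\epsilon$ is even. To check this we may forget the circle action.

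In weight $w \geq 1$, the spectrum $\THH(\S[x_i])$ is $\S^{w|x_i|} \oplus \S^{w|x_i|+1}$, and in weight $0$ it is $\S$. So each weight of $N_i^{\epsilon_i}$ is either zero or an even sphere. For $i \geq 1$, the weight filtration of $N_i^{\epsilon_i}$ has layers of increasing connectivity, on which $\THH(\S[x_i])$ acts through its augmentation to $\S$. Now $B \otimes_{\S[x_1] \otimes \dots \otimes \S[x_j]} \S$ is the discrete ring $\Z_{(p)}$, regarded as an $\S[x_0]$-algebra via $x_0 \mapsto p$. Since $\THH$ preserves relative tensor products, $M_\epsilon$ is the limit of a tower whose layers have increasing connectivity and are finite sums of even shifts of
\[
	Q^{\epsilon_0} = \THH(\Z_{(p)}) \otimes_{\THH(\S[x_0])} N_0^{\epsilon_0}.
\]
The spectrum $Q^0$ is $\THH(\Z_{(p)}/\S[x_0])$. After $p$-completion, its homotopy groups form a polynomial ring over $\Z_p$ on a class of degree two~\cite[Proposition 11.10]{BMS19}. The spectrum $Q^1$ is the cofiber of $\THH(\Z_{(p)}) \to Q^0$. This map is an isomorphism on $\pi_0$, and by B\"okstedt's calculation the other homotopy groups of its source lie in odd degrees. So the $p$-completion of $Q^1$ is even as well. This proves that $\TC^-(B) \in \cat{T}$.

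Finally, let $A$ be a connective $\E_1$-algebra over $B$. Then $\THH(A)$ is a $\T$-equivariant $\THH(B)$-module. Each of the two products in~\eqref{equation:TR} is therefore a module over $\TC^-(B)$, and lies in $\cat{T}$ by Lemma~\ref{lemma:telescope}. Hence so does the fiber $\TR(A)$.
\end{proof}

Let $\MUP = \MU[u^{\pm 1}]$, with $|u| = 2$, be periodic complex cobordism with its $\E_\infty$-structure as a Thom spectrum.

\begin{proposition} \label{proposition:monochromatic}
Let $V$ be a finite spectrum of type $j \geq 1$, and let $A = \tau_{\geq 0}(\End(V) \otimes L_{K(j)}\MUP)$. Then $\TR(A) \in \cat{T}$.
\end{proposition}

\begin{proof}
Put $B = \BP\langle j \rangle$, $E_0 = L_{K(j)}\MUP$ and $E' = L_{K(j)}(\MUP \otimes B)$. The sequence $p, v_1, \dots, v_{j-1}$ is regular on $\MU_*$ and on $\MU_*B$. Let $I$ be the ideal that it generates. Then $E_0$ and $E'$ are even and periodic. The rings $\pi_0E_0$ and $\pi_0E'$ are the $I$-adic completions of $\MU_*[v_j^{-1}]$ and $\MU_*B[v_j^{-1}]$, with the grading forgotten.

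The ring $\pi_0E_0/I$ carries the universal formal group law $G$ of height exactly $j$. Let $G'$ be the law obtained from that of $B_*/I = \F_p[v_j]$ by sending $v_j$ to $v_j(G)$. Then $\pi_0E'/I$ classifies strict isomorphisms from $G$ to $G'$. By Lazard's theorem~\cite[Lecture 14]{Lur10}, it is the colimit of a sequence of faithfully flat finite \'etale extensions starting from $\pi_0E_0/I$. By completeness and the invariance of \'etale algebras~\cite[\S7.5]{Lur17}, this sequence lifts to faithfully flat finite \'etale maps of $\E_\infty$-rings $E_0 \to E_1 \to \cdots$, and there is a map of $\E_3$-rings under $E_0$
\[
	E_\infty = \colim_k E_k \to E'.
\]
This map becomes an equivalence after applying $\MU/I \otimes_{\MU} -$. The $\MU$-module $\End(V) \otimes \MU$ is perfect and $I$-power torsion, so it lies in the thick subcategory generated by $\MU/I$. Hence $\End(V) \otimes E_\infty \simeq \End(V) \otimes E'$ as $\E_1$-rings.

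We apply Proposition~\ref{proposition:splitting} with $R_k = \tau_{\geq 0}E_k$. By flatness,
\[
	A_\infty \simeq \tau_{\geq 0}(\End(V) \otimes E_\infty) \simeq \tau_{\geq 0}(\End(V) \otimes E'),
\]
and the last ring is an $\E_1$-algebra over $B$. So $\TR(A_\infty) \in \cat{T}$ by Proposition~\ref{proposition:BPn}, and $\TR(A)$ is a retract of it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:telescope}]
Since $\K(A)$ is a $\K(\MU)$-module, it suffices to treat $A = \MU$. We first pass to $\MUP$ by the usual argument for the fundamental theorem of K-theory. Let $\MU[u]$ be the free $\E_1$-$\MU$-algebra on $u$, and let $\cat{N}$ be the kernel of the localization $\Perf(\MU[u]) \to \Perf(\MUP)$. Letting $u$ act by zero gives a functor $\Perf(\MU) \to \cat{N}$, and the forgetful functor is a retraction of it. The composite $\K(\MU) \to \K(\cat{N}) \to \K(\MU[u])$ is null, by additivity applied to $\Sigma^2M[u] \to M[u] \to M$. So $\K(\MU) \to \K(\cat{N})$ lifts to $\Sigma^{-1}\K(\MUP)$, and $\K(\MU)$ is a retract of $\Sigma^{-1}\K(\MUP)$.

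By Lemma~\ref{lemma:telescope}, it remains to show that $T(h) \otimes \K(\MUP)$ is $L_h$-local for every $h \geq 2$. We use two results of~\cite{LMMT24}. For every $\E_1$-ring $C$ and every $h \geq 2$, the maps
\[
	\K(C) \to \K(L_h^fC) \qquad \text{and} \qquad \K(C) \leftarrow \K(\tau_{\geq 0}C) \to \TC(\tau_{\geq 0}C)
\]
are $T(h)$-equivalences. By the first result we may replace $\MUP$ by $L_h^f\MUP$. For $1 \leq j \leq h$, choose a finite spectrum $V_j$ of type $j$. It generates the kernel of the finite localization $L_{j-1}^f$, so there is a fiber sequence
\[
	\K(\End(V_j) \otimes L_j^f\MUP) \to \K(L_j^f\MUP) \to \K(L_{j-1}^f\MUP).
\]
The spectrum $\K(L_0^f\MUP)$ is a $\K(\Q)$-module, so it is $T(h)$-acyclic by Mitchell's theorem~\cite{Mit90}. Since $\MUP \in \cat{T}$, the ring in the left-hand term is $\End(V_j) \otimes L_{K(j)}\MUP$. Let $A_j$ be its connective cover. By the second result, the left-hand term is $T(h)$-equivalent to $\TC(A_j)$. After $p$-completion, this is the fiber of an endomorphism of $\TR(A_j)$, so it lies in $\cat{T}$ by Proposition~\ref{proposition:monochromatic}. Induction on $j$ finishes the proof.
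\end{proof}

The last assertion of Theorem~\ref{theorem:B} follows, because $L_{T(n)}Y$ and $L_{K(n)}Y$ are the completions of $L_n^fY$ and $L_nY$ at a finite spectrum of type $n$. We can now deduce Corollary~\ref{corollary:D}.

\begin{corollary}
If $R$ is a $T(n)$-local $\E_\infty$-algebra over $\MU$, then the sheaf on continuous finite $\Z_p^\times$-sets with values $L_{T(n+1)}\K(R[\omega_{p^r}^{(n)}])$ is a hypersheaf.
\end{corollary}

\begin{proof}
All the rings involved are $\MU$-algebras. By Theorem~\ref{theorem:B}, the sheaf agrees with its $K(n+1)$-local version, which is a hypersheaf by the cyclotomic hyperdescent theorem of~\cite{BMCSY}.
\end{proof}

\section{Chromatic convergence results}

We now prove Theorems~\ref{theorem:C} and~\ref{theorem:A}. In this section, $R$ is a connective $\E_2$-ring such that $H_*(R; \Z_{(p)})$ is polynomial on classes $x_1, x_2, \dots$ of positive even degree, with finitely many in each degree.

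\begin{theorem} \label{theorem:complete}
The spectra $\TR(R)$ and $\TC(R)$ are chromatically complete.
\end{theorem}

The proof rests on a description of the circle action on $\MU \otimes \THH(R)$, where $\T$ acts trivially on $\MU$. We do not need any information about the cyclotomic Frobenius.

\begin{proposition} \label{proposition:resolution}
There is a fiber sequence of $\MU$-modules with $\T$-action
\[
	\MU \otimes \THH(R) \to N \to N',
\]
where each of $N$ and $N'$ has the form $\bigoplus_\alpha \Sigma^{m_\alpha}\MU$ with trivial action, and only finitely many $m_\alpha$ lie below any given bound.
\end{proposition}

\begin{proof}
The Atiyah--Hirzebruch spectral sequence shows that $\MU_*R$ is polynomial over $\MU_*$ on lifts of the $x_i$. These lifts define maps of $\E_1$-$\MU$-algebras $\MU \otimes \S[x_i] \to \MU \otimes R$. The target is an $\E_2$-$\MU$-algebra, so we can multiply them to obtain an equivalence of $\E_1$-$\MU$-algebras
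\[
	\MU \otimes \bigotimes_i \S[x_i] \simeq \MU \otimes R.
\]
Taking Hochschild homology relative to $\MU$ gives a $\T$-equivariant equivalence
\[
	\MU \otimes \THH(R) \simeq \MU \otimes \bigotimes_i \THH(\S[x_i]).
\]
For a free $\E_1$-ring we have
\[
	\THH(\S[x]) \simeq \S \oplus \bigoplus_{w \geq 1} \T_+ \otimes_{C_w} (\S^{|x|})^{\otimes w}.
\]
Since $|x|$ is even, $(\S^{|x|})^{\otimes w}$ is the sphere of a complex representation of $C_w$. By the Thom isomorphism, the $w$th summand becomes $\Sigma^{w|x|}\MU \otimes (\T/C_w)_+$ after tensoring with $\MU$. The product $\T/C_w \times \T/C_{w'}$ is isomorphic to $\T/C_{\gcd(w, w')} \times S^1$, with trivial action on the second factor. Hence $\MU \otimes \THH(R)$ is the sum of $\MU$ and of modules $\Sigma^m\MU \otimes (\T/C_g)_+$, with finitely many for each $m \geq 0$.

Let $\lambda^g$ be the character of $\T$ with kernel $C_g$. There is a cofiber sequence $(\T/C_g)_+ \to S^0 \to S^{\lambda^g}$, and $\MU \otimes S^{\lambda^g} \simeq \Sigma^2\MU$ with trivial action. The sum of these sequences over all the summands is the required one.
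\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:complete}]
Put $X = \THH(R)$, and regard $\MU \otimes X$ as a cyclotomic spectrum using the trivial structure on $\MU$. The map $\MU \otimes \TR^r(X) \to \TR^r(\MU \otimes X)$ is an equivalence, since the layers of both towers are homotopy orbits. The towers are uniformly bounded below and $\MU$ is connective of finite type, so
\[
	\MU \otimes \TR(R) \simeq \TR(\MU \otimes X) \simeq \fib\Big( \prod_{r \geq 0} (\MU \otimes X)^{hC_{p^r}} \to \prod_{r \geq 1} (\MU \otimes X)^{tC_{p^r}} \Big).
\]
Let $N$ be as in Proposition~\ref{proposition:resolution}. The connectivity of its summands tends to infinity. So $N$ is also the product of its summands, and the same is true of its homotopy orbits. It follows that $\prod_r N^{hC_{p^r}}$ and $\prod_r N^{tC_{p^r}}$ are products of shifts of the modules $\MU^{hC_{p^r}}$ and $\MU^{tC_{p^r}}$. Their homotopy groups are
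\[
	\MU_*[[t]]/[p^r](t) \qquad \text{and} \qquad \MU_*((t))/[p^r](t).
\]
The module $\MU_*[[t]]$ is flat by coherence, and so is its localization $\MU_*((t))$. The series $[p^r](t)$ is a nonzerodivisor. So the two displayed modules have flat dimension at most $1$, for every $r$. By Lemma~\ref{lemma:convergent}(2), both products are $2$-convergent. The same holds for $N'$.

By Lemma~\ref{lemma:convergent}(1), the spectrum $\MU \otimes \TR(R)$ is $8$-convergent. As $\TR(R)$ is connective, it is chromatically complete by Proposition~\ref{proposition:HR}. The assertion for $\TC(R)$ follows by taking the fiber of $F - 1$.
\end{proof}

For a spectrum $Y$, write $\Phi(Y) = \varprojlim_n C_nY$ for the fiber of the chromatic completion map. The functor $\Phi$ is exact and inverts $p$-adic equivalences. Blumberg--Mandell--Yuan~\cite[\S1]{BMY2} prove that
\[
	\Phi(\K(\S)) \simeq \Sigma^{-3}I_{\Z/p^\infty}\K(\Z).
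\]
They also show that $\Phi(\K(\S_{(p)}))$ is the fiber of a map from $\bigoplus_{\ell \neq p} \Sigma^{-2}I_{\Z/p^\infty}\K(\F_\ell)$ to $\Sigma^{-2}I_{\Z/p^\infty}\K(\Z)$. In both cases, the homotopy groups lie in degrees at most $-2$. The next corollary therefore completes the proof of Theorem~\ref{theorem:C}.

\begin{corollary} \label{corollary:fiber}
Suppose that $\pi_0R$ is $\Z$ or $\Z_{(p)}$, and let $S$ be $\S$ or $\S_{(p)}$ accordingly. Then the unit induces an equivalence $\Phi(\K(S)) \simeq \Phi(\K(R))$.
\end{corollary}

\begin{proof}
The map $S \to R$ is an isomorphism on $\pi_0$. By the Dundas--Goodwillie--McCarthy theorem~\cite{DGM13}, the fibers of $\K(S) \to \K(R)$ and $\TC(S) \to \TC(R)$ agree after $p$-completion. By Theorem~\ref{theorem:complete}, which also applies to $S$, the functor $\Phi$ vanishes on $\TC(S)$ and on $\TC(R)$.
\end{proof}

Finally, we combine the two halves of the argument to obtain Theorem~\ref{theorem:A}.

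\begin{corollary}
The fiber of $\K(\MU)_{(p)} \to \varprojlim_n L_n^f\K(\MU)$ is $\Sigma^{-3}I_{\Z/p^\infty}\K(\Z)$. The map $\K(\BP)_{(p)} \to \varprojlim_n L_n^f\K(\BP)$ is an isomorphism on $\pi_i$ for every $i \geq 0$.
\end{corollary}

\begin{proof}
The spectrum $\BP$ is an $\E_4$-ring~\cite{BM13}. It is even, so it receives an $\E_2$-map from $\MU$~\cite{CM15} and is an $\E_1$-algebra over $\MU$. By Theorem~\ref{theorem:telescope}, we may replace $L_n^f$ by $L_n$ for both rings. Both have polynomial homology, so Corollary~\ref{corollary:fiber} applies.
\end{proof}

\begin{remark}
We do not settle the other case raised in~\cite{BMY2}, that of the sphere. As noted there, $\S$ is a retract of $\K(\S)$. A positive answer would therefore imply that $\S_{(p)} \to \varprojlim_n L_n^f\S$ is an isomorphism on homotopy groups in large degrees, which is not known. For the rings $\mathrm{MSp}$ and $X(m)$ we likewise obtain only the chromatic statement, since the \'etale tower of Proposition~\ref{proposition:monochromatic} depends on a complex orientation.
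\end{remark}

\end{document}
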